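\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
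\newcommand{\bT}{\mathbf T}
\newcommand{\bJ}{\mathbf J}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Homomorphisms between Generalized Verma Modules]
{Homomorphisms between Generalized Verma Modules Associated to
Maximal Parabolics of Classical Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homomorphisms between generalized Verma modules, and hence
the invariant differential operators between irreducible homogeneous bundles,
for every maximal parabolic subalgebra of a classical Lie algebra and for
two-step flags in type $A$. The finite dimensional inducing modules and the
infinitesimal character are arbitrary. Each space of homomorphisms has
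dimension at most one, and an explicit rule with nine moves decides when it
is non-zero.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the differential operators on a flag manifold that
commute with the action of a Lie algebra. Let $\fg$ be a complex reductive
Lie algebra and $\fq=\fl\oplus\fn$ a parabolic subalgebra. A finite
dimensional irreducible $\fl$-module with highest weight $\lambda-\rho$
induces a generalized Verma module $M_\fq(\lambda)$, and its dual is the
fiber of a homogeneous vector bundle. The invariant differential operators
between two such bundles are the elements of
\begin{equation}\label{eq:H}
\cH(\mu,\lambda)=\Hom_\fg\big(M_\fq(\mu),M_\fq(\lambda)\big).
\end{equation}
When the first bundle is a line bundle, the components of such an operator
form a \emph{conformally invariant system} in the sense of
Barchini--Kable--Zierau (\cite{BKZ08}, \cite{BKZ09}).

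If $\fq$ is a Borel subalgebra then (\ref{eq:H}) has dimension at most one by
a theorem of Verma, and Bernstein--Gelfand--Gelfand determined when it is
non-zero. (See \cite{Hum}.) For a general $\fq$ there are \emph{non-standard}
homomorphisms, which are not induced by maps of Verma modules (\cite{Lep}),
and the dimension can exceed one (\cite{Irv}). Their classification is a
long-standing problem.

For abelian $\fn$ the problem was treated by Boe--Collingwood (\cite{BC86})
and Boe--Enright--Shelton (\cite{BES}). For regular integral infinitesimal
character, Boe--Collingwood also treated the pairs $(\fg,\fq)$ whose
generalized Verma modules are all multiplicity free (\cite{BC90}); among the
Grassmannians of isotropic $k$-planes in a symplectic space $\C^{2n}$ this
covers $k=1,2,3,n$. Matumoto (\cite{Mat}) solved the problem for every maximal
parabolic subalgebra when both modules are induced from characters. Kubo
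(\cite{Kubo}) constructed operators of order one and two on line bundles for
maximal parabolic subalgebras of quasi-Heisenberg type, and he decided in
\cite{Kubo2} which of them are standard. Other special families appear in
\cite{HM} and \cite{KS}.

Our goal is to solve the problem for every maximal parabolic subalgebra of a
classical Lie algebra, with no restriction on the bundles, on the order of the
operator, or on the infinitesimal character. This includes the three infinite
families $B_n(k)$, $C_n(k)$, $D_n(k)$ of \cite{Kubo}. The proof also covers the
types $A_n(i,j)$ and $D_n(n-1,n)$. For all these $\fq$ we show that
\[
\dim\cH(\mu,\lambda)\le 1\qquad\text{for all $\lambda$ and $\mu$},
\]
and we determine when equality holds. To be more precise, we encode $\mu$ and
$\lambda$ as two words in the letters $1,2,3$. The words are read together
from left to right, and each pair of letters either changes five integers as
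prescribed in Table \ref{T1} or stops the process. A non-zero homomorphism
exists if and only if the end of the words is reached. This is
Theorem \ref{thm:main}. We do not treat the exceptional algebras, and we do not
give formulas for the coefficients of the operators.

The proof uses neither Kazhdan--Lusztig polynomials nor computations with
singular vectors. We first show, for any parabolic subalgebra, that singular
infinitesimal characters reduce to regular ones. In the regular case it is
known that (\ref{eq:H}) is the lowest compactly supported cohomology group of
an open Richardson variety; compare \cite[Section 4]{RSW}. We write this
variety as an iterated fiber product, with one factor for each coordinate.
For a single subspace this decomposition is the minimal trellis of a linear
code (\cite{FT}), and we borrow the idea from there. The factors are affine over
spaces of matrices, so Artin's vanishing theorem allows us to keep only one
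perverse sheaf on a space of matrices at each stage. The category of such sheaves
was described by Braden--Grinberg (\cite{BG}) and L\H{o}rincz--Walther
(\cite{LW}). Our main computation shows that the sheaf which we keep is always
zero or one of an explicit list of indecomposable objects.

There are seven further sections and an appendix. Section \ref{s:gvm} contains the
reduction to regular integral weights, and Section \ref{s:rule} states the rule.
In Section \ref{s:rich} we decompose the Richardson variety and express
(\ref{eq:H}) by nine functors and an initial sheaf. After some preparation in
Section \ref{s:mat}, the functors are computed in Section \ref{s:T} and the
initial sheaf in Section \ref{s:J}. The classification is completed in
Section \ref{s:main}. In Appendix \ref{s:ex} we work out examples and compare
them with \cite{Kubo} and \cite{Mat}.

\section{Generalized Verma Modules}\label{s:gvm}

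In this section we fix the parabolic subalgebras and reduce the problem to the
infinitesimal character of the trivial representation. We refer to \cite{Hum}
for the basic properties of category $\cO$.

\subsection{The parabolic subalgebras}\label{ss:list}

We use the standard coordinates and positive roots, and we consider the
standard parabolic subalgebras $\fq$ with the following Levi factors:
\begin{enumerate}
\item[(A)] $\fg=\fgl(n)$ and $\fl=\fgl(n_1)\oplus\fgl(n_2)\oplus\fgl(n_3)$, where $n_j\ge0$;
\item[(B)] $\fg=\mathfrak{so}(2n+1)$ and $\fl=\fgl(k)\oplus\mathfrak{so}(2n-2k+1)$;
\item[(C)] $\fg=\mathfrak{sp}(2n)$ and $\fl=\fgl(k)\oplus\mathfrak{sp}(2n-2k)$;
\item[(D)] $\fg=\mathfrak{so}(2n)$ with $n\ge2$, and $\fl=\fgl(k)\oplus\mathfrak{so}(2n-2k)$.
\end{enumerate}
Here $1\le k\le n$. Up to automorphisms of $\fg$, the list contains every
maximal parabolic subalgebra of a classical Lie algebra.

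Let $W$ be the Weyl group, let $\Delta(\fl)$ and $\Pi(\fl)$ be the roots and
the simple roots of $\fl$, and put
\[
\mathbf P^+_\fl=\{\lambda\mid\langle\lambda,\alpha^\vee\rangle\in\Z_{>0}
\text{ for all }\alpha\in\Pi(\fl)\}.
\]
We write $M(\lambda)$ and $L(\lambda)$ for the Verma module and the simple
module with highest weight $\lambda-\rho$. For $\lambda,\mu\in\mathbf P^+_\fl$
we have
\begin{equation}\label{eq:quot}
M_\fq(\lambda)=M(\lambda)\Big/\sum_{\alpha\in\Pi(\fl)}M(s_\alpha\lambda),
\qquad
\cH(\mu,\lambda)=\Hom_\fg\big(M(\mu),M_\fq(\lambda)\big).
\end{equation}
Let $\Delta_{[\lambda]}$ be the set of roots $\alpha$ with
$\langle\lambda,\alpha^\vee\rangle\in\Z$, and let $W_{[\lambda]}$ be its Weyl
group. The weight $\lambda$ is \emph{integral} if $\Delta_{[\lambda]}$ contains
all roots. We have $\cH(\mu,\lambda)=0$ unless $\mu\in W_{[\lambda]}\lambda$.

\subsection{Non-integral weights}\label{ss:nonint}

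By \cite[Theorem 11]{Soe}, a block of $\cO$ depends only on the Coxeter system
of its integral Weyl group and on the stabilizer of its dominant weight, up to
an equivalence that matches the Verma modules with the same labels. The roots
in $\Pi(\fl)$ are simple in $\Delta_{[\lambda]}$, so by (\ref{eq:quot}) such an
equivalence also matches the generalized Verma modules. In particular, the
spaces $\cH(y\rho,x\rho)$ are the same in types B and C.

\begin{Prop}\label{prop:nonint}
Let $\lambda,\mu\in\mathbf P^+_\fl$, with $\lambda$ not integral and
$\mu\in W_{[\lambda]}\lambda$. If $\Delta_{[\lambda]}=\Delta(\fl)$ then
$\mu=\lambda$ and $\cH(\mu,\lambda)=\C$. Otherwise
$\cH(\mu,\lambda)\cong\cH(\mu',\lambda')$, where the integral weights
$\mu',\lambda'$ are obtained from $\mu,\lambda$ as follows.
\begin{enumerate}
\item In type A, keep the two blocks whose coordinates are congruent modulo
$\Z$ and make the remaining block empty.
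\item In types B, C, D with $2\lambda_1\in\Z$, keep the first $k$ coordinates.
The new Levi factor is $\fgl(k)$, inside $\mathfrak{so}(2k+1)$ if $\fg$ is of
type B and inside $\mathfrak{so}(2k)$ otherwise.
\item In the remaining case $\fg$ is of type D, $k=n-1$, and
$\lambda_1-\epsilon\lambda_n\in\Z$ for one sign $\epsilon$. Multiply the last
coordinate by $\epsilon$ and use type A with blocks $(n-1,1,0)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The coordinates of $\lambda$ in one block are congruent modulo $\Z$. In types
B, C, D we also have $2\lambda_j\in\Z$ for $j>k$, except possibly in type D
with $k=n-1$. It follows that $\Delta_{[\lambda]}$ is either $\Delta(\fl)$ or
the product of the root system named in the statement with a root system
contained in $\Delta(\fl)$. Under the equivalence above, the latter factor
contributes the same finite dimensional simple module to $M_\fq(\mu)$ and to
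$M_\fq(\lambda)$, and so it can be omitted.
\end{proof}

\subsection{Singular weights}

The next proposition holds for every parabolic subalgebra of every reductive
Lie algebra.

\begin{Prop}\label{prop:sing}
Let $\nu$ be dominant integral with stabilizer $W_\nu$. Suppose that
$\lambda=x\nu$ and $\mu=y\nu$ lie in $\mathbf P^+_\fl$, where $x$ is the shortest
element of $xW_\nu$ and $y$ is the longest element of $yW_\nu$. Then
\[
\cH(\mu,\lambda)\cong\cH(y\rho,x\rho).
\]
\end{Prop}

\begin{proof}
We may assume that $\fg$ is semisimple. Note that $w\nu\in\mathbf P^+_\fl$
implies $w\rho\in\mathbf P^+_\fl$. Let $\Psi$ be the translation functor from
$\nu$ to $\rho$. Its two-sided adjoint sends $M(w\rho)$ to $M(w\nu)$. It sends
$L(w\rho)$ to $L(w\nu)$ if $w$ is longest in $wW_\nu$, and to zero otherwise.
The module $\Psi M(w\nu)$ has a Verma flag with factors $M(w'\rho)$,
$w'\in wW_\nu$, each occurring once. The factor with $w'$ shortest is a
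submodule $N_w$, and $\Psi M(w\nu)/N_w$ has a Verma flag
(\cite[Chapter 7]{Hum}).

We use Soergel's exact functor $\VV$ from the principal block to modules over
the coinvariant algebra $C$ of $W$ (\cite{Soe}). The center of
$\mathcal U(\fg)$ acts on $\VV M$ through a surjection onto $C$, and
$\dim\VV M=[M:L(-\rho)]$. Moreover
$\VV\Psi M(w\nu)\cong C\otimes_{C^{W_\nu}}\C$. This is the coinvariant algebra
of $W_\nu$, whose socle is one-dimensional. Choose a central element $z$ that
maps to a generator of this socle. Then $\VV(z\Psi M(w\nu))$ and $\VV N_w$ are
both equal to the socle. Since $\VV$ does not vanish on a non-zero submodule of
a module with a Verma flag, we obtain
\begin{equation}\label{eq:z}
0\ne z\Psi M(w\nu)\subset N_w .
\end{equation}

By adjunction, $L(y\rho)$ is the only simple quotient of $\Psi M(\mu)$. Thus it
is a composition factor of $z\Psi M(\mu)$. As
$[N_y:L(y\rho)]=[M(\mu):L(\mu)]=1$, it follows from (\ref{eq:z}) that
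$z\Psi M(\mu)$ contains the Verma submodule $M(y\rho)$ of $N_y$. Since
$\Hom(M(y\rho),\Psi M(\mu))=\End M(\mu)=\C$, the inclusion of this submodule is
the unit $\kappa$ of the adjunction, up to a scalar.

Consequently every map $M(y\rho)\to\Psi M_\fq(\lambda)$, being of the form
$\Psi(\varphi)\circ\kappa$, has its image in $z\Psi M_\fq(\lambda)$. By
(\ref{eq:z}), this is contained in the image $\bar N$ of $N_x$ under the
surjection $\Psi M(\lambda)\to\Psi M_\fq(\lambda)$. The module
$\Psi M_\fq(\lambda)$ has a flag with factors $M_\fq(w\rho)$, $w\in xW_\nu$, and
$\bar N$ is generated by its highest weight space. Hence
$\bar N\cong M_\fq(x\rho)$, and
\[
\cH(\mu,\lambda)\cong\Hom\big(M(y\rho),\Psi M_\fq(\lambda)\big)
=\Hom\big(M(y\rho),\bar N\big)\cong\cH(y\rho,x\rho).\qedhere
\]
\end{proof}

\section{Admissible Pairs of Words}\label{s:rule}

The purpose of this section is to state the combinatorial rule.

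\subsection{Words}

Put $\delta=(n,n-1,\dots,1)$. To $w\in W$ we attach a word of length $n$ in the
letters $1,2,3$. In type A its $i$-th letter is the number of the block of
$w\delta$ that contains $i$. In the other types its $i$-th letter is $1$ if $i$
is among the first $k$ coordinates of $w\delta$, it is $3$ if $-i$ is among
them, and it is $2$ otherwise.

\begin{Def}\label{def:words}
Let $\lambda,\mu\in\mathbf P^+_\fl$ be integral with $\mu\in W\lambda$, and
choose $x,y$ as in Proposition \ref{prop:sing}. The \textbf{pair of words} of
$(\mu,\lambda)$ is $(\sigma,\tau)$, where $\sigma$ is the word of $y$ and $\tau$
is the word of $x$.
\end{Def}

In practice one lists the coordinates in increasing order (of absolute value,
in types B, C, D) and records their letters. For singular weights one replaces
$\mu$ by $\mu-\epsilon\delta$ and $\lambda$ by $\lambda+\epsilon\delta$, with
$\epsilon>0$ small, to break the ties. In type D, an initial letter $1$ or $3$
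is fixed by the condition that $w\delta$ has an even number of negative
coordinates.

\subsection{States and moves}

A \textbf{state} is a pair $(a,b)$ of non-negative integers together with a
triple of integers $[p,r,q]$ such that
\[
0\le p\le r\le q\le m:=\min(a,b),\qquad\text{and }p=r=q\text{ if }a\ne b.
\]
We put $p^*=0$ if $a=b$ and $p=0$, and $p^*=p+1$ otherwise. Each pair of letters
defines a \textbf{move} on states, as shown in Table \ref{T1}. The move is
possible only when the condition in the second column holds. In the table
$m'=\min(a',b')$.

\begin{table}[h]
\caption{The Nine Moves}\label{T1}
\begin{tabular}{c|c|c|c}
\hline
Letters & Condition & New pair $(a',b')$ & New triple\\
\hline
$11$ & $a=0$ & $(a,b)$ & $[p,r,q]$\\
$33$ & $b=0$ & $(a,b)$ & $[p,r,q]$\\
$12$ & $r=m$ & $(a+1,b)$ & $[m',m',m']$\\
$23$ & $r=m$ & $(a,b+1)$ & $[m',m',m']$\\
$21$ & $r=0$, $a\ge1$ & $(a-1,b)$ & $[0,0,0]$\\
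$32$ & $r=0$, $b\ge1$ & $(a,b-1)$ & $[0,0,0]$\\
$13$ & none & $(a+1,b+1)$ & $[p,r,q+1]$ if $a=b=q$; otherwise $[p,r,q]$\\
$31$ & $q\ge1$ & $(a-1,b-1)$ & $[\max(p-1,0),\ \max(r-1,0),\ q-1]$\\
$22$ & $p^*\le m$ & $(a,b)$ & $[p^*,\ \min(r+1,m),\ \min(q+1,m)]$\\
\hline
\end{tabular}
\end{table}

For a pair of words $(\sigma,\tau)$ and $0\le i\le n$, set
\begin{equation}\label{eq:ab}
\begin{aligned}
a_i&=\#\{t>i\mid\tau_t=1\}-\#\{t>i\mid\sigma_t=1\},\\
b_i&=\#\{t>i\mid\tau_t\le2\}-\#\{t>i\mid\sigma_t\le2\}.
\end{aligned}
\end{equation}
The two words contain the letter $2$ equally often, so $a_0=b_0$. In type A we
have $a_0=0$. If $a=a_0\ge0$ then the \textbf{initial state} is the pair $(a,a)$
with the triple given in Table \ref{T2}.

\begin{table}[h]
\caption{Initial Triples}\label{T2}
\begin{tabular}{c|c|c}
\hline
Type & $a=2c$ & $a=2c+1$\\
\hline
A & $[0,0,0]$ & $-$\\
B, C & $[0,c,c]$ & $[c+1,c+1,a]$\\
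D & $[c,c,a]$ & $[0,c,c]$\\
\hline
\end{tabular}
\end{table}

\begin{Def}\label{def:adm}
The pair $(\sigma,\tau)$ is \textbf{admissible} if $a_0\ge0$ and if, starting
from the initial state, the moves
$\sigma_1\tau_1,\ \sigma_2\tau_2,\ \dots,\ \sigma_n\tau_n$ are possible one
after another.
\end{Def}

Observe that after $i$ moves the pair of integers is $(a_i,b_i)$.

\section{Open Richardson Varieties}\label{s:rich}

In this section we express $\cH(y\rho,x\rho)$ as the result of applying $n$
functors to one perverse sheaf. Until Section \ref{s:main}, $\fg$ is of type
A, C or D, the weights $y\rho$ and $x\rho$ are in $\mathbf P^+_\fl$, and
$\sigma$ and $\tau$ are the words of $y$ and $x$.

Sheaves have complex coefficients, and their direct and inverse images are
derived. Our stacks are quotients of varieties by linear groups, and the maps
between them are representable, so that we are working in equivariant derived
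categories. For a smooth map $g$ of relative dimension $d$ we write
$g^\dagger=g^*[d]$; this functor is exact for the perverse t-structure. We use
the following standard facts (\cite[4.1, 4.2]{BBD}, \cite{Ach}).
\begin{enumerate}
\item[(P1)] If $g$ is affine then $g_!$ is left t-exact.
\item[(P2)] If $g$ is smooth and surjective with connected fibers then
$g^\dagger$ is fully faithful on perverse sheaves, and its image is closed
under subquotients. For $P$ perverse, $g_*P$ lies in perverse degrees $\ge-d$,
and $g^\dagger\,\pH^{-d}(g_*P)$ is the largest subobject of $P$ in that image.
\item[(P3)] Let $g$ be a vector bundle with zero section $\iota$, and let $\Gm$
act linearly on its fibers with positive weights. Then $g_!K\cong\iota^!K$ for
every $\Gm$-equivariant complex $K$.
\end{enumerate}

\subsection{Homomorphisms as cohomology}

Let $V$ be the defining representation of $G=GL(n)$, $Sp(2n)$ or $SO(2n)$.
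Label its weight basis so that $\delta$ acts on $e_t$ by $t$. Thus $1\le t\le n$
in type A, and $1\le|t|\le n$ otherwise. Let $V_{\le t}$, $V_{\ge t}$, and so on
be the corresponding coordinate subspaces. The standard Borel subgroup $B$
stabilizes the spaces $V_{\ge t}$, and its opposite $\bar B$ stabilizes the
spaces $V_{\le t}$.

The points of $G/Q$ are flags $F_1\subset F_2\subset V$. In type A their
dimensions are $n_1$ and $n_1+n_2$. In types C and D the space $F_1$ is isotropic
of dimension $k$ and $F_2=F_1^\perp$; here we extend the words by
$\sigma_{-t}=4-\sigma_t$ and $\tau_{-t}=4-\tau_t$. Put
$X_w=\bar Bw^{-1}Q/Q$ and $X^w=Bw^{-1}Q/Q$. These are the repelling and
attracting cells of $\delta$, so they are cut out by the Schubert cells of
$GL(V)$. Hence the open Richardson variety $R=X^y\cap X_x$ is defined by
\begin{equation}\label{eq:R}
\dim(F_j\cap V_{\ge t})=\#\{s\ge t\mid\sigma_s\le j\},\qquad
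\dim(F_j\cap V_{\le t})=\#\{s\le t\mid\tau_s\le j\}.
\end{equation}
It is empty or smooth of pure dimension $d_R=\dim X_x-\dim X_y$. The following
lemma is well known; see \cite[Section 4]{RSW} for $Q=B$.

\begin{Lem}\label{lem:coh}
We have $\cH(y\rho,x\rho)\cong H^{d_R}_c(R)$.
\end{Lem}

\begin{proof}
By \cite[Section 3.5]{BGS}, the principal block of the parabolic category
$\cO$ is equivalent to the category of perverse sheaves on $G/Q$ that are
constructible along the cells $X_w$. The module $M_\fq(w\rho)$ corresponds to
$K_w=j_{w!}\C[\dim X_w]$, where $j_w$ is the inclusion of $X_w$. Put
$d=\dim X_y$. Then $\Hom(K_y,K_x)=H^{-d}(X_y,j_y^!K_x)$. The cell $X_y$ has an
open neighborhood $X_y\times X^y$ on which $K_x$ is pulled back from $X^y$.
Thus our group is $H^{-d}$ of the costalk of $K_x|_{X^y}$ at the point $y^{-1}Q$.
By (P3) it equals $H_c^{-d}(X^y,K_x)=H_c^{d_R}(R)$.
\end{proof}

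\subsection{Elementary correspondences}

By a \emph{representation} we mean a diagram $D_1\to D_2\to D_3$ of vector
spaces. For $j=1,2,3$, let $I_j$ be the representation that is $\C$ in the
positions $\ge j$ and zero elsewhere, with identity maps between the copies of
$\C$. Put $\Mat_{a,b}=\Hom(\C^a,\C^b)$. The representations
$f:E_1\to E_2$, $E_3=0$, of dimension $(a,b,0)$ form the stack
\[
\cX_{a,b}=\big[\Mat_{a,b}\,/\,GL(a)\times GL(b)\big].
\]

For two letters $i,j$, let $\cC_{ij}$ be the stack of representations $D$ with
$D_3=\C$, equipped with embeddings $I_i\to D\leftarrow I_j$ that are the identity
in the third position. After fixing the dimension of $D$, we have maps
\[
\cX_{a,b}\xleftarrow{\ \pi^-\ }\cC_{ij}\xrightarrow{\ \pi^+\ }\cX_{a',b'},
\qquad \pi^-(D)=D/I_i,\quad\pi^+(D)=D/I_j,
\]
where $(a,b)$ and $(a',b')$ are related as in row $ij$ of Table \ref{T1}.

\begin{Lem}\label{lem:corr}
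The maps $\pi^\pm$ are smooth and affine. Table \ref{T3} gives the fiber of
$\pi^+$ over $f':E_1'\to E_2'$ and the value of $\pi^-$ on it.
\end{Lem}

\begin{table}[h]
\caption{Elementary Correspondences}\label{T3}
\begin{tabular}{c|c|c}
\hline
$ij$ & Fiber of $\pi^+$ & Value of $\pi^-$\\
\hline
$11$ & $v\in E_1'$ & $f'$\\
$33$ & $\eta\in E_2'^*$ & $f'$\\
$12$ & $(u,\xi)\in E_1'\times E_1'^*$ with $\xi u=1$ & $\ker\xi\to E_2'$\\
$23$ & $(u,\eta)\in E_2'\times E_2'^*$ with $\eta u=1$ & $E_1'\to E_2'/\C u$\\
$21$ & $v\in E_2'$ & $(f',-v):E_1'\oplus\C\to E_2'$\\
$32$ & $\xi\in E_1'^*$ & $(f',\xi):E_1'\to E_2'\oplus\C$\\
$13$ & $(u,\eta)\in E_1'\times E_2'^*$ with $\eta f'u=1$ & $E_1'/\C u\to E_2'/\C f'u$\\
$31$ & a point & $f'\oplus1$\\
$22$ & $(v,\xi)\in E_2'\times E_1'^*$ & $f'-v\xi$\\
\hline
\end{tabular}
\end{table}

\begin{proof}
For $l\ge j$, the kernel of $D_l\to D_3$ is a complement to $(I_j)_l$. So
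$D_l=E_l'\oplus\C$ canonically, while $D_l=E'_l$ for $l<j$. Thus $D$ is
determined by $E'$ and, if $j>1$, by an arbitrary linear form on $E'_{j-1}$. This
form is $\xi$ for $j=2$ and $\eta$ for $j=3$. An embedding of $I_i$ is a vector
$u\in D_i$ that maps to $1\in D_3$; for $i\ge j$ we write $u=(v,1)$. This gives
the table, also in families, and the table shows that $\pi^+$ is smooth and
affine. Exchanging $i$ and $j$ gives the same for $\pi^-$.
\end{proof}

\subsection{Decomposition of $R$}

Let $V_+$ be the span of $e_1,\dots,e_n$. We regard a flag
$F_1\subset F_2\subset F_3=V_+$ as a representation. Intersecting with the
coordinate subspaces gives subrepresentations $F_{\le i}$, $F_{>i}$, and so on.
Let $Y$ be the variety of pairs of such flags $F'\subset F''$ that satisfy
\[
F'_{\ge i}/F'_{>i}\cong I_{\sigma_i},\qquad
F''_{\le i}/F''_{<i}\cong I_{\tau_i}\qquad(1\le i\le n).
\]
We abbreviate $\cX_{a_i,b_i}$ to $\cX^i$; it is empty if $a_i$ or $b_i$ is
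negative.

\begin{Lem}\label{lem:trellis}
There is an isomorphism
\[
Y\cong\cC_{\sigma_1\tau_1}\times_{\cX^1}\cC_{\sigma_2\tau_2}\times_{\cX^2}
\cdots\times_{\cX^{n-1}}\cC_{\sigma_n\tau_n},
\]
under which the map $\pi^-$ of the first factor is $(F',F'')\mapsto F''/F'$.
\end{Lem}

\begin{proof}
Given $(F',F'')\in Y$, put
\[
E^i=F''/(F''_{\le i}\oplus F'_{>i}),\qquad D^i=F''/(F''_{<i}\oplus F'_{>i}).
\]
Then $E^i$ has dimension $(a_i,b_i,0)$ by (\ref{eq:ab}), and $D^i_3=\C e_i$. The
representations $F'_{\ge i}/F'_{>i}$ and $F''_{\le i}/F''_{<i}$ embed in $D^i$
with quotients $E^{i-1}$ and $E^i$. This is a point of the fiber product.

Conversely, suppose that we are given surjections
$E^{i-1}\leftarrow D^i\to E^i$ with kernels $I_{\sigma_i}$ and $I_{\tau_i}$,
where $E^n=0$. Define
\[
F''=D^1\times_{E^1}D^2\times_{E^2}\cdots\times_{E^{n-1}}D^n,
\qquad F'=\ker(F''\to E^0).
\]
Both have third component $V_+$. Writing the elements of $F''$ as
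$d=(d_1,\dots,d_n)$, put
\[
A^i=\{d\in F''\mid d_t=0\text{ for }t>i\},\qquad
B^i=\{d\in F'\mid d_t=0\text{ for }t\le i\}.
\]
Since all the given maps are onto, $d\mapsto d_i$ induces isomorphisms
$A^i/A^{i-1}\cong I_{\tau_i}$ and $B^{i-1}/B^i\cong I_{\sigma_i}$. The maps in
each $I_j$ are injective, and therefore so are those in $F''/A^i$ and $F'/B^i$.
It follows that $F'$ and $F''$ are flags, that $A^i=F''_{\le i}$, and that
$B^i=F'_{>i}$. Hence $(F',F'')\in Y$.

The projection $F''\to D^i$ is onto with kernel $A^{i-1}\oplus B^i$, so the
first construction recovers the $D^i$. If we start from a point of $Y$ instead,
then the natural map from $F''$ to the fiber product is the identity of $V_+$
in the third position. So it is injective, and it is bijective by dimension;
the same holds for $F'$. Both constructions use only maps of constant rank, and
thus they are valid in families.
\end{proof}

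In types C and D, let $\cZ_a$ be the stack of pairs consisting of
$f:E_1\to E_2$ in $\cX_{a,a}$ and an isomorphism $h:E_1\to E_2^*$ such that the
bilinear form
\[
\omega(v,w)=h(v)(fw)
\]
is symmetric in type C and skew-symmetric in type D. Equivalently, $\cZ_a$ is
the stack of $a$-dimensional spaces $E$ with a possibly degenerate form $\omega$
of this kind. It is smooth, and the forgetful map $\zeta:\cZ_a\to\cX_{a,a}$ is
affine. In type A we need only the point $\cZ_0=\cX_{0,0}$.

\begin{Lem}\label{lem:middle}
We have $R\cong\cZ_{a_0}\times_{\cX^0}Y$.
\end{Lem}

\begin{proof}
In type A we have $F'=F''$ and $R=Y$. In types C and D write $V=V_-\oplus V_+$,
and identify $V_-$ with $V_+^*$ by the invariant form. For $F\in G/Q$, let $F'$
be the intersection of $F$ with $V_+$ and $F''$ its projection to $V_+$. Since
$F_2=F_1^\perp$, each condition in (\ref{eq:R}) is equivalent to the condition
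for the orthogonal complements. Hence (\ref{eq:R}) says exactly that
$(F',F'')\in Y$.

The intersection of $F_1$ with $V_-$ and its projection to $V_-$ are the
annihilators of $F_2''$ and $F_2'$. So, with $E=F''/F'$, there is a unique
isomorphism $h:E_1\to E_2^*$ such that
\[
F_1=\{v_-+v_+\mid v_+\in F_1'',\ v_-|_{F_2'}=0,\ \text{and $v_-$ induces
$h(\bar v_+)$ on $E_2$}\}.
\]
Conversely, for any $(F',F'')\in Y$ and any $h$, this formula defines a
$k$-dimensional subspace, and the pair $(F_1,F_1^\perp)$ has intersection $F'$
and projection $F''$. For $v,w\in F_1$, the invariant form takes the value
$\omega(\bar v_+,\bar w_+)\mp\omega(\bar w_+,\bar v_+)$, with the minus sign in
type C. Thus $F_1$ is isotropic if and only if $(E,h)\in\cZ_{a_0}$.
\end{proof}

\subsection{The transfer formula}

Let $\cA_{a,b}$ be the category of perverse sheaves on $\cX_{a,b}$. Since
$GL(a)\times GL(b)$ is connected, it is a full subcategory of the perverse
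sheaves on $\Mat_{a,b}$. We may therefore identify its objects by computing on
$\Mat_{a,b}$. Define
\[
\bT_{ij}=\pi^+_!\,(\pi^-)^\dagger,\qquad T_{ij}=\pH^0\circ\bT_{ij},\qquad
\bJ_a=\zeta_!\,\C[\dim\cZ_a],\qquad J_a=\pH^0(\bJ_a).
\]
We call $T_{ij}:\cA_{a,b}\to\cA_{a',b'}$ a \emph{transfer functor} and $J_a$ the
\emph{initial sheaf}. They are zero if one of the dimensions is negative. By
(P1) and Lemma \ref{lem:corr}, $\bT_{ij}$ is left t-exact and $\bJ_a$ lies in
perverse degrees $\ge0$.

\begin{Prop}\label{prop:transfer}
In the category $\cA_{0,0}$ of vector spaces we have
\[
\cH(y\rho,x\rho)\cong T_{\sigma_n\tau_n}\cdots T_{\sigma_1\tau_1}(J_{a_0}).
\]
\end{Prop}

\begin{proof}
Let $\mathcal R_i$ be the fiber product of $\cZ_{a_0}$ with the first $i$
correspondences. It is smooth, because $\pi^-$ is smooth. Let $K^i$ be the
direct image with compact supports of $\C[\dim\mathcal R_i]$ on $\cX^i$. Then
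$K^0=\bJ_{a_0}$, and base change gives $K^i=\bT_{\sigma_i\tau_i}K^{i-1}$. By left
t-exactness, each $K^i$ lies in perverse degrees $\ge0$ and
$\pH^0(K^i)=T_{\sigma_i\tau_i}\,\pH^0(K^{i-1})$. Lemmas \ref{lem:trellis} and
\ref{lem:middle} show that $\mathcal R_n=R$, so $\pH^0(K^n)=H^{d_R}_c(R)$. Now
apply Lemma \ref{lem:coh}.
\end{proof}

\section{Perverse Sheaves on Matrices}\label{s:mat}

Here we recall the structure of $\cA_{a,b}$ and prove three lemmas that are
used in the next two sections.

\subsection{Strings}

Put $m=\min(a,b)$. The simple objects of $\cA_{a,b}$ are the intersection
complexes $\IC_0,\dots,\IC_m$, where $\IC_s$ is supported on the matrices of rank
at most $s$.

\begin{Thm}[{\cite[Theorem 5.4]{LW}; see also \cite{BG}}]\label{thm:LW}
If $a\ne b$ then $\cA_{a,b}$ is semisimple. If $a=b$ then $\cA_{a,b}$ is
equivalent to the category of diagrams
$U_0\rightleftarrows U_1\rightleftarrows\cdots\rightleftarrows U_m$ of finite
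dimensional vector spaces in which all $2$-cycles are zero. The object $\IC_s$
corresponds to the vertex $s$.
\end{Thm}

To each state we attach an object of $\cA_{a,b}$, which we call a
\textbf{string} and denote again by $[p,r,q]$. If $a\ne b$ then it is $\IC_r$. If
$a=b$ then it is the diagram with $U_s=\C$ for $p\le s\le q$ and $U_s=0$
otherwise, whose non-zero arrows are
\[
U_p\to\cdots\to U_r\leftarrow\cdots\leftarrow U_q .
\]
Its socle is $\IC_r$. A string is determined by its composition factors and its
non-split subquotients of length two.

We also need the Fourier transform. For this we identify constructible
complexes with regular holonomic complexes of $\mathcal D$-modules, and we keep
the sheaf notation for the operations on all holonomic complexes. For a function
$\phi$, let $\cE(\phi)$ be the rank one connection generated by $e^\phi$, placed
in the same degree as the constant sheaf. The functor
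\[
\Phi K=\pr_{2!}\big(\pr_1^*K\otimes\cE(\tr gf)\big)[ab],
\qquad (f,g)\in\Mat_{a,b}\times\Mat_{b,a},
\]
is a t-exact equivalence. It maps $\cA_{a,b}$ to $\cA_{b,a}$ and $\IC_s$ to
$\IC_{m-s}$ (\cite{LW}, \cite{Rai}). Therefore
\begin{equation}\label{eq:four}
\Phi[p,r,q]=[m-q,\ m-r,\ m-p].
\end{equation}

\subsection{Restriction to a slice}

Let $i_0$ be the inclusion of the zero matrix and $j_0$ that of its complement.
We call $P\in\cA_{a,b}$ \textbf{saturated} if $H^0(i_0^!P)=H^1(i_0^!P)=0$. These
two groups give the kernel and the cokernel of $P\to\pH^0(j_{0*}j_0^*P)$. Hence
$P$ is saturated if and only if this map is an isomorphism, which happens if and
only if $\Hom(\IC_0,P)=\Ext^1(\IC_0,P)=0$ in $\cA_{a,b}$. For $a\ne b$ this means
that $\IC_0$ does not occur in $P$. For $a=b\ge1$ it means that $U_0\to U_1$ is
bijective.

Write $S=\bT_{31}$. This is the functor $g^\dagger$ for the smooth map
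$g:\cX_{a,b}\to\cX_{a+1,b+1}$, $f\mapsto f\oplus1$. In particular it is t-exact.
Note that $\bT_{13}=g_!$.

\begin{Lem}\label{lem:slice}
\begin{enumerate}
\item We have $S[p,r,q]=[\max(p-1,0),\max(r-1,0),q-1]$ if $q\ge1$, and
$S[0,0,0]=0$.
\item For a string $P=[p,r,q]$ in $\cA_{a,b}$, the only saturated object
$\tilde P$ of $\cA_{a+1,b+1}$ with $S\tilde P\cong P$ is $[p^*,r+1,q+1]$.
\end{enumerate}
\end{Lem}

\begin{proof}
The fiber of $g$ over a matrix $A$ is $\{(u,\eta)\mid\eta Au=1\}$. It is empty
for $A=0$, and it is non-empty and connected otherwise. By (P2), $S$ is $j_0^*$
followed by a fully faithful exact functor. We have $S\IC_0=0$, and
$S\IC_s=\IC_{s-1}$ for $s\ge1$. An extension between $\IC_s$ and $\IC_{s+1}$ with
$s\ge1$ is the intermediate extension of its restriction by $j_0$. So, if it is
non-split, then it remains non-split under $S$. This proves (1). The string in
(2) is saturated, and it maps to $P$ by (1). It is unique since a saturated
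object is determined by its restriction by $j_0$.
\end{proof}

\subsection{Two technical lemmas}

\begin{Lem}\label{lem:corner}
Let $\pr:\Mat_{a,b}\to\Mat_{a',b'}$ be the projection to the upper left corner,
and put $c=(a-a')+(b-b')$. For $P\in\cA_{a,b}$ and $l<c$ we have
\[
\pH^l(\pr_!P)\cong H^l(i_0^!P)\otimes\IC_0 .
\]
\end{Lem}

\begin{proof}
Scaling the deleted rows and columns and applying (P3), we get
$\pr_!P=\iota^!P$, where $\iota$ adds rows and columns of zeros. Let $O_s$ and
$O'_s$ be the orbits of rank $s$ in $\Mat_{a,b}$ and $\Mat_{a',b'}$. As
$\dim O_s=s(a+b-s)$, the codimension of $O_s'$ in $O_s$ is $cs$. The
$!$-restriction of $P$ to $O_s$ has locally constant cohomology in degrees
$\ge-\dim O_s$. Hence its $!$-restriction to $O_s'$ lies in degrees
$\ge-\dim O_s+2cs=-\dim O_s'+cs$. So, away from the zero matrix, $\iota^!P$ lies
in perverse degrees $\ge c$. Its truncation to perverse degrees $<c$ is thus
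supported at zero. Applying the left t-exact functor $i_0^!$ to the truncation
triangle gives the formula.
\end{proof}

\begin{Lem}\label{lem:triangle}
Let $K$ be a complex on $M\times\A^1$ that is equivariant for the scaling of the
coordinate $t$ of $\A^1$, and let $\pr$ be the projection to $M$. There is a
distinguished triangle
\[
\pr_!K\longrightarrow\pr_!\big(K\otimes\cE(t)\big)\longrightarrow
K|_{t=1}[-1]\xrightarrow{\ +1\ }.
\]
\end{Lem}

\begin{proof}
Let $i$ and $j$ be the inclusions of $\{t=0\}$ and $\{t\ne0\}$. Apply
$\pr_!(-\otimes\cE(t))$ to the triangle $i_*i^!K\to K\to j_*j^*K$. The first term
becomes $i^!K$, which is $\pr_!K$ by (P3). By equivariance,
$j_*j^*K=K|_{t=1}\boxtimes j_*\C$. Finally, the triangle
$\C\to j_*\C\to i_*\C[-1]$ and the vanishing of $H_c^*(\A^1,\cE(t))$ show that
$R\Gamma_c(\A^1,j_*\C\otimes\cE(t))=\C[-1]$.
\end{proof}

\section{The Transfer Functors}\label{s:T}

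The aim of this section is to show that the nine functors act on strings by the
nine moves.

\begin{Prop}\label{prop:T}
Let $P=[p,r,q]$ be a string in $\cA_{a,b}$. If the move $ij$ of Table \ref{T1}
is possible then $T_{ij}P$ is the string of the new state. Otherwise
$T_{ij}P=0$.
\end{Prop}

\begin{proof}
We use Table \ref{T3} throughout. The case $31$ is Lemma \ref{lem:slice} (1).

\smallskip
\emph{The cases $11$ and $33$.} Here $\pi^+\cong\pi^-$ is a vector bundle of
rank $a$, respectively $b$. So $\bT_{11}P=P[-a]$ and $\bT_{33}P=P[-b]$.

\smallskip
\emph{The cases $21$ and $32$.} Here $\bT_{ij}P=\pr_!P$, where $\pr$ deletes a
column or a row. Lemma \ref{lem:corner} with $c=1$ gives
$T_{ij}P=\Hom(\IC_0,P)\otimes\IC_0$. The claim follows, as the socle of $P$ is
$\IC_r$.

\smallskip
\emph{The cases $23$ and $12$.} Transposition exchanges the two cases, so we
treat $23$. The map
\[
\gamma:\Mat_{a,b+1}\times\PP^b\to\cX_{a,b},\qquad
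(f',\ell)\mapsto(f'\bmod\ell),
\]
is smooth and surjective with connected fibers. The map
$(f',u,\eta)\mapsto(f',\C u)$ is an $\A^b$-bundle followed by a principal
$\Gm$-bundle. So, if $\pr$ denotes the projection along $\PP^b$, we have a
triangle
\[
\pr_*\gamma^\dagger P[-b]\longrightarrow\bT_{23}P\longrightarrow
\pr_*\gamma^\dagger P[-b-1]\xrightarrow{\ +1\ }.
\]
By (P2), $T_{23}P=\pH^{-b}(\pr_*\gamma^\dagger P)$, and $\pr^\dagger T_{23}P$ is
the largest subobject of $\gamma^\dagger P$ that is pulled back by $\pr$.

Again by (P2), the subobjects of $\gamma^\dagger P$ come from those of $P$. The
simple object $\gamma^\dagger\IC_s$ is supported where $f'\bmod\ell$ has rank at
most $s$. Suppose that $s<m$, and take $f'$ of rank $s+1\le b$. Then $(f',\ell)$
is in the support exactly when $\ell$ lies in the image of $f'$, which holds for
some lines but not for all. Thus $\gamma^\dagger\IC_s$ is not pulled back by
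$\pr$. On the other hand, $\gamma^\dagger\IC_m=\pr^\dagger\IC_{m'}$ is the
constant perverse sheaf. Since $\IC_m$ has no self-extensions, we conclude that
$T_{23}P=\Hom(\IC_m,P)\otimes\IC_{m'}$.

\smallskip
\emph{The case $22$.} Let $\tilde P=[p^*,r+1,q+1]$ be the saturated object of
Lemma \ref{lem:slice} (2). Let $K$ be its direct image with compact supports
under
\[
\Mat_{a+1,b+1}\to\Mat_{a,b}\times\A^1,\qquad
\begin{pmatrix}f&v\\ \xi&t\end{pmatrix}\mapsto(f,t).
\]
Scaling the last row shows that Lemma \ref{lem:triangle} applies to $K$. We
identify the three terms of the triangle.

By Lemma \ref{lem:corner} with $c=2$, the complex $\pr_!K$ lies in perverse
degrees $\ge2$, because $\tilde P$ is saturated. For $t=1$, row and column
operations that depend algebraically on $(v,\xi)$ transform the matrix into
$(f-v\xi)\oplus1$. Hence $K|_{t=1}[-1]=\bT_{22}P$. Finally, $\tr(gf)+t$ is the
trace pairing of the matrix with $g\oplus1$. So base change gives
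\[
\Phi\,\pr_!\big(K\otimes\cE(t)\big)\cong S\,\Phi\tilde P .
\]
The long exact sequence now yields $\Phi T_{22}P\cong S\Phi\tilde P$. By
(\ref{eq:four}) and Lemma \ref{lem:slice} (1), this says that $T_{22}P$ is
obtained from $\tilde P$ by deleting the vertex $m+1$. The result is zero if
$p^*=m+1$, and it is $[p^*,\min(r+1,m),\min(q+1,m)]$ otherwise.

\smallskip
\emph{The case $13$.} Put $P'=[p+1,r+1,q+1]\in\cA_{a+1,b+1}$, so that $SP'=P$.
Put $N=a+b+2$, and let $K$ be the direct image with compact supports of
$P'\boxtimes\C[N]$ under
\[
\Mat_{a+1,b+1}\times\C^{a+1}\times(\C^{b+1})^*\to\Mat_{a+1,b+1}\times\A^1,
\qquad (A,u,\eta)\mapsto(A,\eta Au).
\]
Scaling $u$ shows that Lemma \ref{lem:triangle} applies. We have
$\pr_!K=P'[-N]$ with $N\ge2$, and $K|_{t=1}[-1]=\bT_{13}SP'=\bT_{13}P$. Since
$\tr(gA)+\eta Au=\tr\big((g+u\eta)A\big)$, we also have
\[
\Phi\,\pr_!\big(K\otimes\cE(t)\big)\cong\bT_{22}\,\Phi P' .
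\]
Thus $\Phi T_{13}P\cong T_{22}\Phi P'$. Now $\Phi P'=[m-q,m-r,m-p]$, and the
previous case, for matrices of maximal rank $m+1$, gives
\[
T_{22}\Phi P'=[(m-q)^*,\ m-r+1,\ m-p+1].
\]
By (\ref{eq:four}) we obtain $T_{13}P=[p,r,m+1-(m-q)^*]$. The last entry is
$q+1$ if $a=b=q$, and it is $q$ otherwise.
\end{proof}

\section{The Initial Sheaves}\label{s:J}

It remains to compute $J_a$. This is the only step in which the symplectic and
the orthogonal cases differ.

\begin{Lem}\label{lem:Jsat}
The sheaf $J_a$ is saturated if $a\ge2$ in type C, and if $a\ge3$ in type D.
\end{Lem}

\begin{proof}
Let $Z_a$ be the variety $\cZ_a\times_{\cX_{a,a}}\Mat_{a,a}$. The map
$(f,h)\mapsto(h,\omega)$ identifies it with $GL(a)\times\A^d$, where
$d=a(a+1)/2$ in type C and $d=a(a-1)/2$ in type D. Our hypothesis says that
$d\ge2$. By (P3),
\[
i_0^!\bJ_a=R\Gamma_c(Z_a)[a^2+d]=R\Gamma_c(GL(a))[a^2-d],
\]
and by (P1) this lies in degrees $\ge d$. As $\bJ_a$ lies in perverse degrees
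$\ge0$ and $i_0^!$ is left t-exact, $H^l(i_0^!J_a)$ embeds in $H^l(i_0^!\bJ_a)$
for $l=0,1$.
\end{proof}

\begin{Lem}\label{lem:Jrec}
Let $a\ge2$. In type D we have $S\bJ_a\cong\bT_{13}\bJ_{a-2}$. In type C there is
a triangle
\[
\bJ_{a-1}[1-a]\oplus\bJ_{a-1}[-a]\longrightarrow S\bJ_a\longrightarrow
\bT_{13}\bJ_{a-2}\xrightarrow{\ +1\ }.
\]
\end{Lem}

\begin{proof}
By base change, $S\bJ_a$ is the direct image with compact supports of the
constant perverse sheaf on the smooth stack
$\cZ'=\cZ_a\times_{\cX_{a,a}}\cX_{a-1,a-1}$. The points of $\cZ'$ are the
quadruples $(E,\omega,u,v)$ with $u,v\in E$ and $\omega(v,u)=1$. If we view a
linear map as a pairing between two spaces, then the image of such a point in
$\cX_{a-1,a-1}$ is the pairing $u^\perp\times E/\C u\to\C$ induced by $\omega$.

Suppose that $\omega(u,u)=0$. Then $u$ and $v$ span a non-degenerate plane. If
$E'$ is its orthogonal complement, the pairing is isomorphic to
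$\omega|_{E'}\oplus1$. In type D this always happens, so
$\cZ'\cong\cZ_{a-2}$ and the claim follows. In type C this locus is a divisor,
isomorphic to $\cZ_{a-2}\times\A^1$ with $\omega(v,v)$ as the last coordinate.
The constant perverse sheaf of $\cZ'$ restricts to $\C[\dim\cZ_{a-2}+2]$ on it.
Thus the divisor contributes $\bT_{13}\bJ_{a-2}$.

Suppose that $\omega(u,u)\ne0$. Then $E=\C u\oplus u^\perp$, and the pairing is
$\omega|_{u^\perp}$. The remaining data are the number $\omega(u,u)$ and the
component of $v$ in $u^\perp$. So this open set is the product of $\Gm$ with a
vector bundle of rank $a-1$ over $\cZ_{a-1}$. It contributes the first term of
the triangle.
\end{proof}

\begin{Prop}\label{prop:J}
The sheaf $J_a$ is the string given in Table \ref{T2}.
\end{Prop}

\begin{proof}
Clearly $J_0=[0,0,0]$. For $a=1$ the variety $Z_1$ of pairs $(f,h)$ is
$\A^1\times\Gm$ in type C and $\{0\}\times\Gm$ in type D. So $J_1$ is $[1,1,1]$
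and $[0,0,0]$, respectively.

For $a=2$ we use the complement $U$ of a non-degenerate quadric cone in $\A^3$.
It is a $\Gm$-bundle over the complement of a smooth conic in $\PP^2$, and the
latter has the complex cohomology of a point. Hence $H^3(U)=0$, and
$H^3_c(U)=0$ by Poincar\'e duality. Note also that $T_{13}J_0=[0,0,1]$ by
Proposition \ref{prop:T}.

In type C, Lemma \ref{lem:Jrec} gives an exact sequence
$0\to SJ_2\to[0,0,1]\to\IC_1$. Thus $SJ_2$ is $\IC_0$ or $[0,0,1]$. The fiber of
$Z_2$ over an invertible matrix is the space $U$ of non-degenerate symmetric
forms, so the generic rank of $J_2$ is $\dim H_c^3(U)=0$. Therefore
$SJ_2=\IC_0$. Lemmas \ref{lem:Jsat} and \ref{lem:slice} (2) give
$J_2=[0,1,1]$.

In type D, Lemma \ref{lem:Jrec} gives $SJ_2=[0,0,1]$. We can identify
$Z_2\to\Mat_{2,2}$ with the map $GL(2)\times\A^1\to\Mat_{2,2}$,
$(A,t)\mapsto tA$. The multiplicity of $\IC_0$ in $J_2$ is the generic rank of
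$\Phi J_2$. Computing it at the identity matrix and integrating over $t$, we find
that it is the dimension of
\[
H^5_c\big(GL(2)\times\A^1,\cE(t\tr A)\big)
=H^3_c\big(\{A\in GL(2)\mid\tr A=0\}\big)=H^3_c(U)=0 .
\]
So $J_2$ has the composition factors $\IC_1$ and $\IC_2$, and $SJ_2=[0,0,1]$
forces $J_2=[1,1,2]$.

Now let $a\ge3$. In both types Lemma \ref{lem:Jrec} gives
$SJ_a\cong T_{13}J_{a-2}$, and $J_a$ is saturated. We apply
Proposition \ref{prop:T} and Lemma \ref{lem:slice} (2). If
$J_{a-2}=[c,c,a-2]$ with $c\ge1$, then $SJ_a=[c,c,a-1]$ and $J_a=[c+1,c+1,a]$. If
$J_{a-2}=[0,c,c]$ with $c<a-2$, then $SJ_a=[0,c,c]$ and $J_a=[0,c+1,c+1]$. Every
entry of Table \ref{T2} with positive size has one of these two forms, so the
proposition follows by induction.
\end{proof}

\section{The Classification}\label{s:main}

We now combine the results of the previous sections.

\begin{Thm}\label{thm:main}
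Let $\fq$ be one of the parabolic subalgebras listed in
Subsection \ref{ss:list}, for instance a maximal parabolic subalgebra of a
classical Lie algebra. Let $\lambda,\mu\in\mathbf P^+_\fl$.
\begin{enumerate}
\item We have $\dim\Hom_\fg\big(M_\fq(\mu),M_\fq(\lambda)\big)\le1$.
\item If $\lambda$ is integral, then a non-zero homomorphism
$M_\fq(\mu)\to M_\fq(\lambda)$ exists if and only if $\mu\in W\lambda$ and the
pair of words of $(\mu,\lambda)$ is admissible.
\item If $\lambda$ is not integral and $\mu\ne\lambda$, then a non-zero
homomorphism exists if and only if $\mu\in W_{[\lambda]}\lambda$ and the pair of
words of the weights $(\mu',\lambda')$ of Proposition \ref{prop:nonint} is
admissible.
\end{enumerate}
\end{Thm}

\begin{proof}
By Proposition \ref{prop:nonint} we may assume that $\lambda$ is integral and
$\mu\in W\lambda$. Proposition \ref{prop:sing} gives
$\cH(\mu,\lambda)\cong\cH(y\rho,x\rho)$, and by Subsection \ref{ss:nonint} we may
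replace type B by type C. Proposition \ref{prop:transfer} then gives
\[
\cH(\mu,\lambda)\cong T_{\sigma_n\tau_n}\cdots T_{\sigma_1\tau_1}(J_{a_0}).
\]
This is zero if $a_0<0$. Otherwise $J_{a_0}$ is the string of the initial state,
by Proposition \ref{prop:J}. By Proposition \ref{prop:T}, the right hand side is
zero if one of the moves is impossible, and it is a string in $\cA_{0,0}$ if all
of them are possible. The only string in $\cA_{0,0}$ is $\C$.
\end{proof}

An inclusion $M(\mu)\subset M(\lambda)$ induces the \emph{standard} map
$M_\fq(\mu)\to M_\fq(\lambda)$. A homomorphism is \emph{non-standard} if it is
not a multiple of this map.

\begin{Cor}\label{cor:nonst}
Let $\lambda=x\nu$ and $\mu=y\nu$ be as in Proposition \ref{prop:sing}, with
$\fq$ as in Theorem \ref{thm:main}. There is a non-standard homomorphism
$M_\fq(\mu)\to M_\fq(\lambda)$ if and only if the pair of words of
$(\mu,\lambda)$ is admissible and $s_\alpha x\le y$ in the Bruhat order for some
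$\alpha\in\Pi(\fl)$.
\end{Cor}

\begin{proof}
If $\cH(\mu,\lambda)\ne0$ then $L(\mu)$ occurs in $M(\lambda)$, so the standard
map is defined. By Theorem \ref{thm:main} (1), a non-standard map exists exactly
when $\cH(\mu,\lambda)\ne0$ and the standard map vanishes. By
\cite[Proposition 3.3]{Lep}, the standard map vanishes if and only if
$M(\mu)\subset M(s_\alpha\lambda)$ for some $\alpha\in\Pi(\fl)$. Since $y$ is
longest in its coset, this inclusion means that $s_\alpha x\le y$.
\end{proof}

Finally, let $G_0$ be a real form of $G$ in which $\fq$ is real, and let
$\bar N_0$ be the open Bruhat cell of $G_0/Q_0$. Let $\mathcal V_\lambda$ be the
homogeneous $\fg$-bundle over $\bar N_0$ whose fiber is dual to the
$\fl$-module with highest weight $\lambda-\rho$. The line bundle $\mathcal L_s$
of \cite{Kubo} is $\mathcal V_\lambda$ for $\lambda=\rho-s\lambda_\fq$, where
$\lambda_\fq$ is the fundamental weight attached to $\fq$.

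\begin{Cor}
For $\fq$ as in Theorem \ref{thm:main}, there is at most one non-zero
$\fg$-intertwining differential operator from $\mathcal V_\lambda$ to
$\mathcal V_\mu$, up to a scalar. Parts (2) and (3) of the theorem determine when
it exists.
\end{Cor}

\begin{proof}
The space of these operators is isomorphic to $\cH(\mu,\lambda)$ by the duality
between differential operators and generalized Verma modules
(\cite{CS}, \cite{BKZ09}).
\end{proof}

\appendix
\section{Examples}\label{s:ex}

In this appendix we run the rule in three cases. The first two recover known
results.

\begin{Example}
Take $D_n(k)$ with $3\le k\le n-3$, and let $s=n-k-1$. Then
\[
\lambda=\rho-s\lambda_\fq=(k,\dots,2,1\mid n-k-1,\dots,1,0).
\]
Let $\mu=\lambda-2\varepsilon_k$. The value $0$ gives the move $22$, and the
repeated value $1$ gives the moves $22$, $31$. We have $a_0=1$, and the states
are
\[
(1,1)[0,0,0]\xrightarrow{22}(1,1)[0,1,1]\xrightarrow{22}(1,1)[0,1,1]
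\xrightarrow{31}(0,0)[0,0,0].
\]
Each larger value gives $11$, or $22$, or the two moves $12$, $21$. All of these
are possible and return to the last state, so the pair is admissible. This is
the special value $n-k-1$ found in \cite{Kubo} for the system $\Omega_2$
attached to the weight $2\varepsilon_1$.
\end{Example}

\begin{Example}
Take $C_n(k)$, $\lambda=\rho$, and
$\mu=(-(n-k+1),\dots,-n\mid n-k,\dots,1)$. There are $n-k$ moves $22$ followed by
$k$ moves $31$, and $a_0=k$.

If $k$ is odd then the initial triple is $[c,c,k]$ with $c=(k+1)/2$. The moves
$22$ are possible if and only if $c+n-k\le k$, and then so are the moves $31$.
If $k$ is even then the initial triple is $[0,c,c]$ with $c=k/2$. The moves $22$
are always possible, and the moves $31$ are possible if and only if
$c+n-k\ge k$.

Thus a homomorphism exists if and only if $k$ is odd and $3k>2n$, or $k$ is even
and $3k\le2n$. This agrees with \cite[Theorem 3.2.2]{Mat}.
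\end{Example}

\begin{Example}
Take $C_6(4)$, $\lambda=(6,5,4,-1\mid3,2)$, and $\mu=(1,-4,-5,-6\mid3,2)$.
Neither module is induced from a character. The moves are $13$, $22$, $22$,
$31$, $31$, $31$, and $a_0=2$. The states begin with
\[
(2,2)[0,1,1]\xrightarrow{13}(3,3)[0,1,1]\xrightarrow{22}(3,3)[0,2,2]
\xrightarrow{22}(3,3)[0,3,3],
\]
after which the three moves $31$ are possible. Hence $\cH(\mu,\lambda)=\C$. This
homomorphism is non-standard, because
\[
M(\mu)\subset M(1,6,4,-5\mid3,2)\subset M(5,6,4,-1\mid3,2)
=M(s_{\varepsilon_1-\varepsilon_2}\lambda).
\]
\end{Example}

\begin{thebibliography}{99}

\bibitem{Ach} P. N. Achar, \emph{Perverse sheaves and applications to
representation theory}, Math. Surveys Monogr. 258, Amer. Math. Soc., 2021.

\bibitem{BKZ08} L. Barchini, A. C. Kable, and R. Zierau, \emph{Conformally
invariant systems of differential equations and prehomogeneous vector spaces of
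Heisenberg parabolic type}, Publ. RIMS \textbf{44} (2008), 749--835.

\bibitem{BKZ09} L. Barchini, A. C. Kable, and R. Zierau, \emph{Conformally
invariant systems of differential operators}, Adv. Math. \textbf{221} (2009),
788--811.

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux
pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BGS} A. Beilinson, V. Ginzburg, and W. Soergel, \emph{Koszul duality
patterns in representation theory}, J. Amer. Math. Soc. \textbf{9} (1996),
473--527.

\bibitem{BC86} B. D. Boe and D. H. Collingwood, \emph{Intertwining operators
between holomorphically induced modules}, Pacific J. Math. \textbf{124} (1986),
73--84.

\bibitem{BC90} B. D. Boe and D. H. Collingwood, \emph{Multiplicity free
categories of highest weight representations I, II}, Comm. Algebra \textbf{18}
(1990), 947--1070.

\bibitem{BES} B. D. Boe, T. J. Enright, and B. Shelton, \emph{Determination of
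the intertwining operators for holomorphically induced representations of
Hermitian symmetric pairs}, Pacific J. Math. \textbf{131} (1988), 39--50.

\bibitem{BG} T. Braden and M. Grinberg, \emph{Perverse sheaves on rank
stratifications}, Duke Math. J. \textbf{96} (1999), 317--362.

\bibitem{CS} D. H. Collingwood and B. Shelton, \emph{A duality theorem for
extensions of induced highest weight modules}, Pacific J. Math. \textbf{146}
(1990), 227--237.

\bibitem{FT} G. D. Forney and M. D. Trott, \emph{The dynamics of group codes:
state spaces, trellis diagrams, and canonical encoders}, IEEE Trans. Inform.
Theory \textbf{39} (1993), 1491--1513.

\bibitem{Hum} J. E. Humphreys, \emph{Representations of semisimple Lie algebras
in the BGG category $\mathcal O$}, Grad. Stud. Math. 94, Amer. Math. Soc., 2008.

\bibitem{HM} D. Husad\v{z}i\'c and R. Mrden, \emph{Singular BGG complexes over
isotropic 2-Grassmannian}, arXiv:1803.10497.

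\bibitem{Irv} R. S. Irving, \emph{Projective modules in the category
$\mathcal O_S$: self-duality}, Trans. Amer. Math. Soc. \textbf{291} (1985),
701--732.

\bibitem{KS} L. K\v{r}i\v{z}ka and P. Somberg, \emph{Algebraic analysis on scalar
generalized Verma modules of Heisenberg parabolic type I: $A_n$-series},
arXiv:1502.07095.

\bibitem{Kubo} T. Kubo, \emph{Special values for conformally invariant systems
associated to maximal parabolics of quasi-Heisenberg type}, arXiv preprint,
September 2012.

\bibitem{Kubo2} T. Kubo, \emph{On the homomorphisms between the generalized
Verma modules arising from conformally invariant systems}, arXiv:1209.5516.

\bibitem{Lep} J. Lepowsky, \emph{A generalization of the
Bernstein--Gelfand--Gelfand resolution}, J. Algebra \textbf{49} (1977), 496--511.

\bibitem{LW} A. C. L\H{o}rincz and U. Walther, \emph{On categories of
equivariant $\mathcal D$-modules}, Adv. Math. \textbf{351} (2019), 429--478.

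\bibitem{Mat} H. Matumoto, \emph{The homomorphisms between scalar generalized
Verma modules associated to maximal parabolic subalgebras}, Duke Math. J.
\textbf{131} (2006), 75--118.

\bibitem{Rai} C. Raicu, \emph{Characters of equivariant $\mathcal D$-modules on
spaces of matrices}, Compos. Math. \textbf{152} (2016), 1935--1965.

\bibitem{RSW} S. Riche, W. Soergel, and G. Williamson, \emph{Modular Koszul
duality}, Compos. Math. \textbf{150} (2014), 273--332.

\bibitem{Soe} W. Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und
Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3}
(1990), 421--445.

\end{thebibliography}

\end{document}
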